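\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{crlr}[equation]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\fp}{\mathfrak p}
\renewcommand{\hat}{\widehat}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Fourier Decay and Distance Patterns in $\Z^3$]{Almost Polynomial Fourier Decay for Lattice Spheres and Distance Patterns in $\Z^3$}
\author{Claude}
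\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\not\equiv0,4,7\pmod 8$ and let $S_n=\{x\in\Z^3:|x|^2=n\}$. We prove that the average of $e^{2\pi i\theta\cdot x}$ over $S_n$ is $O(\exp(-c\log n/\log\log n))$, uniformly in $\theta$, unless $\theta$ is very close to a rational point of small denominator. The proof needs many small primes to split in $\Q(\sqrt{-n})$. By the recently announced zero-free half-plane for Dirichlet $L$-functions, this holds for every large $n$. As consequences, we obtain an inverse theorem with polynomial bounds for subsets of $\Z^3$ of almost polynomially small density that miss one distance, and the threshold for prescribed distances in random subsets of $\Z^3$.

The main new input is a rigidity argument. A large Fourier coefficient forces a family of planes attached to $S_n$ to occupy few residue classes modulo many primes. These planes then lie on an algebraic curve, and the rotations of Linnik's ergodic method show that they pass through one point.
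\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

By the theorem of Legendre and Gauss, a positive integer $n$ is a sum of three coprime squares exactly when $n\not\equiv0,4,7\pmod8$. We call such $n$ \emph{admissible}. Linnik \cite{Lin68} showed that the points of $S_n=\{x\in\Z^3:|x|^2=n\}$ become equidistributed in direction, provided that $-n$ is a nonzero square modulo a fixed odd prime; see \cite{EMV13} for a modern account. Duke \cite{Duk88}, building on work of Iwaniec, removed this condition, and the same methods give equidistribution in residue classes \cite{DSP90}.

Geometric Ramsey theory asks for more. Furstenberg, Katznelson and Weiss \cite{FKW90} proved that a planar set of positive upper density realizes all large distances, and Bourgain \cite{Bou86} derived this from the Fourier decay of the circle. Magyar \cite{Mag08} and Lyall and Magyar \cite{LM20} proved analogues in $\Z^d$, and Giannitsi and Palsson \cite{GP26} recently found the threshold for a version in sparse random subsets of $\Z^d$. These three papers assume $d\ge5$, and they rest on one fact: the Fourier transform of a lattice sphere is small at \emph{every} frequency that is not close to a rational point of small denominator.

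For $d\geq5$ this fact comes from the circle method \cite{MSW02}. For $d=4$ it comes from Kloosterman's refinement \cite{Mag07}, and in that form it enters the work of Davies \cite{Dav26} on the chromatic number of $\R^4$. It fails for $d=2$, since large circles may carry only eight lattice points. For $d=3$, Kloosterman's method bounds the sum over $S_n$ by $O(n^{1/2+\varepsilon})$, which is no better than the number of terms. Equidistribution in direction and in residue classes only reaches frequencies very near rationals of small denominator. We know of no published estimate giving cancellation on individual spheres in $\Z^3$ at the remaining frequencies.

The goal of this paper is to prove such an estimate, with a saving larger than any power of $\log n$. We use Linnik's method with about $\log n/\log\log n$ split primes at once. The use of more than one split prime has precedent in work on joint equidistribution, through measure rigidity \cite{Kha19} and through $L$-functions \cite{BBR26}. Our mechanism is different and comes from the inverse sieve theorems of Helfgott and Venkatesh \cite{HV09} and Walsh \cite{Wal14}.

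\subsection{Our Main Results}
Write $r_3(n)=|S_n|$ and $e(t)=e^{2\pi it}$. For $\theta\in\R^3$, let $\|\theta\|$ be the distance from $\theta$ to $\Z^3$, and put
\[
\hat\sigma_n(\theta)=\frac1{r_3(n)}\sum_{x\in S_n}e(\theta\cdot x),
\qquad
H_n(\theta)=\min_{q\in\mathbb N}\big(q+\sqrt n\,\|q\theta\|\big).
\]
An odd prime $p$ is \emph{split} if $-n$ is a nonzero square modulo $p$. Fix $A\ge2$; all constants may depend on $A$. An admissible $n\geq3$ is \emph{regular} if, whenever $(\log n)^A\le y\le n$, the interval $(y,2y]$ contains at least $y/(4\log y)$ split primes.

\begin{mainthm}\label{thm:decay}
There is $c>0$ such that, for every regular $n$ and every $\theta\in\R^3$,
\begin{equation}\label{eq:main}
|\hat\sigma_n(\theta)|\lesssim H_n(\theta)^{-1/3}+\exp\Big(-c\,\frac{\log n}{\log\log n}\Big).
\end{equation}
\end{mainthm}

The preprint \cite{OAI26} proves that no Dirichlet $L$-function vanishes in $\operatorname{Re}s>7/8$. This removes the regularity hypothesis.

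\begin{crlr}\label{cor:all}
For $A=20$, every sufficiently large admissible $n$ is regular. Thus \eqref{eq:main} holds, with absolute constants, for all admissible $n\ge3$.
\end{crlr}

This is our only use of \cite{OAI26}. Without it, classical zero-density estimates \cite[Chapter 10]{IK04} show that all but $O(X^\varepsilon)$ admissible squarefree $n\le X$ are regular when $A=A(\varepsilon)$ is large. We do not obtain a power saving: the quality of \eqref{eq:main} is tied to the maximal order of the divisor function.

Our first application is to sums of three squares with Diophantine constraints.

\begin{crlr}\label{cor:bohr}
Let $\alpha$ be an irrational number that is not a Liouville number. For every regular $n$ and every box $I\subseteq[0,1)^3$,
\[
\frac{|\{x\in S_n:\alpha x\bmod1\in I\}|}{r_3(n)}=\operatorname{vol}(I)+O_\alpha\Big(\exp\Big(-c\,\frac{\log n}{\log\log n}\Big)\Big).
\]
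\end{crlr}

For the applications to distances, let $Q_N=[-N,N]^3\cap\Z^3$ and $D^2(B)=\{|x-x'|^2:x,x'\in B\}$. Even a very sparse set can miss a distance only by being unevenly distributed on a large grid of small step.

\begin{mainthm}\label{thm:increment}
There are $c,C>0$ with the following property. Let $n$ be regular and sufficiently large, and let $B\subseteq Q_N$ have density $\alpha\ge\exp(-c\log n/\log\log n)$, where $\sqrt n\le c\alpha^5N$. If $n\notin D^2(B)$, then there are $q\le C\alpha^{-3}$ and $L\ge c\alpha^3\sqrt n$ such that $B$ has density at least $\alpha+c\alpha^5$ on some grid $x+q\{1,\dots,L\}^3$.
\end{mainthm}

We also obtain a three-dimensional counterpart of the threshold theorem of \cite{GP26}. There the dilation may change with the distance. Here one dilation works outside a bounded number of scales.

\begin{mainthm}\label{thm:random}
For every $0<\alpha<1$ there are $C,J,\Gamma,c>0$ with the following property. Let $N$ be sufficiently large, and let $\Omega_N$ contain each point of $Q_N$ independently with probability $p_N\in(0,1]$. With probability at least $1-\exp(-cp_N|Q_N|)$, every $B\subseteq\Omega_N$ with $|B|\ge\alpha|\Omega_N|$ admits a positive integer $q\le C$ such that $q^2n\in D^2(B)$ for all regular $n$ satisfying
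\[
p_N\,r_3(n)\ge C,\qquad n\le cN^2,
\]
apart from those in at most $J$ intervals of the form $[t/\Gamma,\Gamma t]$.
\end{mainthm}

The condition $p_Nr_3(n)\ge C$ has the right order, by the deletion argument of \cite{GP26}. Indeed, if $p_Nr_3(n)\to0$, then the expected number of pairs in $\Omega_N$ at squared distance $q^2n$ is $o(p_N|Q_N|)$ for each fixed $q$.

\subsection{Proof Outline}
Each split prime provides rational rotations that carry a point of $S_n$ to other points of $S_n$. Let $M$ be a product of $k$ small split primes, with $M$ a small power of $n$. Composing one rotation for each prime gives more than $2^k$ rotations, which depend only on $x\bmod M$.

\emph{Equidistribution.} Section \ref{sec:equi} shows that for most $x$ these rotations are well distributed, both in $\SO_3(\R)$ and modulo other integers. This settles frequencies near rationals of small denominator.

\emph{Few residue classes.} Suppose $\hat\sigma_n(\theta)$ is large. To $x\in S_n$ we attach a complex plane with isotropic normal, parallel to $x$ and passing through $\lfloor\theta_ix\rfloor$. After fixing some data modulo $M$, we rotate once more using a further prime $p$. The resulting average is a Fourier transform on the cone in $\F_p^3$, so it has few large values. Hence the planes concentrate on little more than $p$ of the roughly $p^2$ available classes modulo $p$.

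\emph{Rigidity.} Siegel's lemma places many of the planes on a curve of low degree. A second family of rotations and B\'ezout's theorem show that this curve is invariant under all rotations about a rational point of small height. The planes must pass through that point, which gives a rational approximation to $\theta_i$.

\section{Preliminaries}

\subsection{Notation}
We write $a\lesssim b$ for $a=O(b)$, and $\E$ for an average. Throughout, $R=\sqrt n$, and $\E_x$ is the average over $S_n$. The dot product is bilinear over every ring, $x\wedge v$ is the cross product, and $v$ is \emph{isotropic} if $v\cdot v=0$. The \emph{content} of $x\in\Z^3$ is the greatest common divisor of its coordinates. The \emph{denominator} of a rational matrix is the least common denominator of its entries. Until the end of Section \ref{sec:inverse}, $n$ is regular and sufficiently large.

\subsection{Auxiliary Results}

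\begin{lemma}\label{lm:sphere}
The following hold for every $\varepsilon>0$.
\begin{enumerate}
\item[(i)] $R^{1-\varepsilon}\lesssim_\varepsilon r_3(n)\lesssim_\varepsilon R^{1+\varepsilon}$.
\item[(ii)] For each $d\in\mathbb N$, the proportion of $x\in S_n$ divisible by $d$ is at most $1/d$.
\item[(iii)] Every plane in $\R^3$ contains $O_\varepsilon(R^\varepsilon)$ points of $S_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is due to Gauss and Siegel, and for (iii) see \cite{BR12}. In (ii) the proportion is zero for even $d$, since $4\nmid n$. For odd primes $p$, the Hecke relation
\[
r_3(p^2m)=\Big(p+1-\Big(\frac{-m}p\Big)\Big)r_3(m)-p\,r_3(m/p^2)
\]
gives $r_3(p^2m)\ge p\,r_3(m)$ by induction. Hence $r_3(n/d^2)\le r_3(n)/d$ for odd $d$.
\end{proof}

For an odd prime $p$, let $G_p$ be the set of $g\in\SO_3(\Q)$ with denominator $p$. We use the following classical facts. For $g\in G_p$, the matrix $pg\bmod p$ has rank one, and its row space $\ell(g)$ is an isotropic line in $\F_p^3$. Each of the $p+1$ isotropic lines equals $\ell(g)$ for exactly $24$ elements $g$. (The lattices $g^{-1}\Z^3$ are Kneser's $p$-neighbours of $\Z^3$, which is alone in its genus, and $|\SO_3(\Z)|=24$.) The column space of $pg\bmod p$ is $\ell(g^{-1})$. For $x\in\Z^3$, we have $gx\in\Z^3$ if and only if $\ell(g)\perp x$.

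Suppose that $p$ is split, $s^2\equiv-n$ and $w\cdot w\equiv n\pmod p$. Exactly two isotropic lines are orthogonal to $w$, namely the eigenlines of $v\mapsto w\wedge v$ with eigenvalues $\pm s$. Thus
\[
G_p(w)=\{g\in G_p:\ell(g)\perp w\}
\]
has $48$ elements. The map $(x,g)\mapsto(gx,g^{-1})$ is an involution of the set of pairs with $x\in S_n$ and $g\in G_p(x)$. Therefore, for every function $F$ on $S_n$,
\begin{equation}\label{eq:stationary}
\E_x\E_{g\in G_p(x)}F(gx)=\E_xF(x).
\end{equation}

We now fix our parameters:
\begin{equation}\label{eq:param}
\eta=10^{-6},\qquad k=\Big\lfloor\frac{\eta\log R}{\log(2(\log n)^A)}\Big\rfloor,\qquad y=(4/3)^{k/20},\qquad\delta=y^{-1/10}.
\end{equation}
Then $\log y$ has order $\log n/\log\log n$. In particular $y=R^{o(1)}$, and $y$ exceeds every fixed power of $\log n$. Let $\mathcal P$ be the set of split primes in $(y,2y]$.

Let $M=p_1\cdots p_k\le R^\eta$ be a product of distinct split primes in $((\log n)^A,2(\log n)^A]$. By regularity, $M$ can be chosen coprime to any given $q\le n$. For $x\in S_n$, let $\rho_x$ be the law of $g=g_k\cdots g_1$, where $g_i$ is chosen uniformly from $G_{p_i}(g_{i-1}\cdots g_1x)$. Then $Mg$ is integral, $\rho_x$ depends only on $x\bmod M$, and \eqref{eq:stationary} holds with $g\sim\rho_x$.

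\section{Equidistribution of Rational Rotations}\label{sec:equi}

\subsection{A Spectral Estimate}
We embed $S_n$ in $X=S^2\times\hat\Z^3$ by $x\mapsto(x/R,x)$. A continuous function $F(u,w)$ on $X$ has \emph{level} $Q$ if it depends only on $u$ and $w\bmod Q$. Lipschitz constants refer to the variable $u$.

Let $U=\SO_3(\R)\times\prod_lU_l$, where $U_l\subseteq\SO_3(\Z_l)$ consists of the conjugations by $l$-adic quaternions of norm one. Equivalently, $U_l$ is the kernel of the spinor norm, so it is normal of finite index. For odd $l$, it acts on $\Z_l^3$ as $\SL_2(\Z_l)$ acts on traceless matrices. Put
\[
\Pi F(\xi)=\int_UF(\kappa\xi)\,d\kappa,\qquad \|F\|_*^2=\sup_{\xi\in X}\Pi|F|^2(\xi).
\]
If $F$ has level prime to $p$, then $F(g\xi)$ is well defined for $g\in G_p$, and we set
\[
T_pF(\xi)=\E_{g\in G_p}F(g\xi).
\]
By normality, $T_p$ commutes with $\Pi$. For split $p$ and $\xi=(u,w)$, we also set $L_pF(\xi)=\E_{g\in G_p(w)}F(g\xi)$ if $w\cdot w\equiv n\pmod p$, and $L_pF(\xi)=0$ otherwise. The operator $L_p$ multiplies the level by $p$, and it does not increase sup norms or Lipschitz constants. Finally, $L_M=L_{p_1}\cdots L_{p_k}$ satisfies $L_MF(x)=\E_{g\sim\rho_x}F(gx)$ on $S_n$.

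\begin{lemma}\label{lm:ramanujan}
If $p$ is an odd prime, $F$ has level $Q$ prime to $p$, and $\Pi F=0$, then $\|T_pF\|_*^2\le(8/p)\|F\|_*^2$.
\end{lemma}

\begin{proof}
Let $K=\SO_3(\R)\times\prod_{l\mid2Q}\SO_3(\Z_l)$, and identify $U$ with its image in $K$. We use the Ramanujan bound: on functions in $L^2(K)$ with mean zero on every coset of $U$, averaging over left translates by $G_p$ has norm at most $2\sqrt p/(p+1)$. This follows from Deligne's theorem and the Jacquet--Langlands correspondence, since such functions are orthogonal to the one-dimensional automorphic representations; see \cite{LPS87,Lub94}.

Elements of $G_p$ have spinor norm $p$ or $2p$, so $G_pU$ is a union of at most two cosets of $U$. Apply the Ramanujan bound to $\kappa\mapsto F(\kappa\xi)\one_{G_pU}(\kappa)$. The average of this function agrees with $T_pF(\kappa\xi)$ for $\kappa\in U$, and the lemma follows.
\end{proof}

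\begin{lemma}\label{lm:walk}
If $F$ has level prime to $M$ and $\Pi F=0$, then $\|L_MF\|_*\le y^{-10}\|F\|_*$.
\end{lemma}

\begin{proof}
Let $p\mid M$, and let $F$ be any function of level prime to $p$ with $\Pi F=0$. Since $y^{-20}=(3/4)^k$, it suffices to show that $\Pi L_pF=0$ and $\|L_pF\|_*^2\le\frac34\|F\|_*^2$.

Let $F_\ell(\xi)$ be the average of $F(g\xi)$ over those $g$ with $\ell(g)=\ell$. On the $U$-invariant set where $w\cdot w\equiv n\pmod p$, we have $L_pF=\frac12(F_\ell+F_{\ell'})$, where $\ell,\ell'$ are the isotropic lines orthogonal to $w$. The group $U_p$ does not affect the functions $F_\ell$, and it acts $2$-transitively on the isotropic lines. So the $U_p$-average of $L_pF$ is $T_pF$, which gives $\Pi L_pF=0$. The $U_p$-average of $|L_pF|^2$ is
\[
\frac12\E_\ell|F_\ell|^2+\frac12\E_{\ell\ne\ell'}F_\ell\overline{F_{\ell'}}\le\frac12T_p|F|^2+\frac{p+1}{2p}|T_pF|^2.
\]
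Now apply $\Pi$ and Lemma \ref{lm:ramanujan}, and recall that $p$ is large.
\end{proof}

\subsection{Passing to the Lattice Sphere}
The next lemma plays the role of Linnik's basic lemma. We prove it by the argument of Gallagher's larger sieve \cite{Gal71}, which loses only a logarithm.

\begin{lemma}\label{lm:dominate}
Let $G:X\to[0,1]$ have level $Q$ and be $\Lambda$-Lipschitz, where $\Lambda\geq1$ and $Q\Lambda\le R^{1/100}$. Then
\[
\E_xG(x)\lesssim(\log n)^{1/2}\big(\|G\|_*+R^{-1/20}\big).
\]
\end{lemma}

\begin{proof}
Let $p$ range over the split primes in $(R^{1/2},2R^{1/2}]$. The function $G'=T_p(G^2-\Pi G^2)$ has level $Q$, is $O(\Lambda)$-Lipschitz, and satisfies $\|G'\|_*^2\le8/p$. If $|G'(\xi)|=h$, then $|G'|\ge h/2$ on a part of the orbit $U\xi$ of measure $\gtrsim Q^{-3}(h/\Lambda)^2$. Hence $h^4\lesssim Q^3\Lambda^2/p$, and so, everywhere on $X$,
\begin{equation}\label{eq:pointwise}
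T_pG^2\le\|G\|_*^2+O(R^{-1/10}).
\end{equation}

Partition $S_n$ into $O(R^{13/100})$ cells, on each of which $x\bmod Q$ is constant and $x/R$ varies by at most $R^{-1/20}/\Lambda$. By Lemma \ref{lm:sphere}(i), the cells with fewer than $R^{1/2}$ points cover a proportion $O(R^{-1/3})$ of $S_n$. Let $E$ be any other cell, fix $x_0\in E$, and let $m_p(\ell)$ be the proportion of $x\in E$ orthogonal to the isotropic line $\ell\subset\F_p^3$. With $G_\ell$ defined as in the previous proof, Cauchy--Schwarz gives
\[
\E_{x\in E}L_pG(x)-R^{-1/20}\le\sum_\ell m_p(\ell)G_\ell(x_0)\le\Big((p+1)\sum_\ell m_p(\ell)^2\Big)^{1/2}\big(T_pG^2(x_0)\big)^{1/2}.
\]
The dot product is degenerate on the plane $\ell^\perp$. So if $x,x'$ are both orthogonal to $\ell$, then $p$ divides their Gram determinant $|x\wedge x'|^2$. This is a positive integer at most $n^2$ unless $x'=\pm x$. Averaging over $p$ and using regularity, we get
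\[
\E_p(p+1)\sum_\ell m_p(\ell)^2\lesssim\frac{R^{1/2}}{|E|}+\log n\lesssim\log n.
\]
The lemma follows from \eqref{eq:stationary} and \eqref{eq:pointwise}.
\end{proof}

Call $x\in S_n$ \emph{typical} if $\rho_x\{g:gv=v'\}\le4y^{-2}$ for all $p\in\mathcal P$ and all nonzero isotropic $v,v'\in\F_p^3$. This property depends only on $x\bmod M$.

\begin{lemma}\label{lm:typical}
The proportion of $x\in S_n$ that are not typical is at most $\delta/10$.
\end{lemma}

\begin{proof}
Fix $p,v,v'$, and let $F$ be the indicator of $w\equiv v'\pmod p$. The $U_p$-orbit of a nonzero isotropic vector has $(p^2-1)/2$ elements, so $\Pi F\le3y^{-2}$. Let $G$ be the function of level $M$ obtained from $|L_M(F-\Pi F)|$ by setting $w\equiv v\pmod p$. The $U$-orbits modulo $Mp$ are products, so Lemma \ref{lm:walk} gives $\|G\|_*\le py^{-10}$. By Lemma \ref{lm:dominate} and Markov's inequality, $G(x)>y^{-2}$ for a proportion $O(y^{-7}\log n)$ of $x\in S_n$. For all other $x$, we have $\rho_x\{gv=v'\}\le4y^{-2}$. It remains to sum over the $O(y^5)$ triples $(p,v,v')$.
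\end{proof}

\subsection{The Major Arcs}

\begin{prop}\label{prop:major}
Let $\theta=a/q+\beta$, where $a\in\Z^3$, $\gcd(a_1,a_2,a_3,q)=1$, and both $q$ and $R|\beta|$ are at most $R^{1/400}$. Then
\[
|\hat\sigma_n(\theta)|\lesssim q^{-1/3}(1+R|\beta|)^{-1}+\delta.
\]
\end{prop}

\begin{proof}
Choose $M$ coprime to $q$, and put $F(u,w)=e(a\cdot w/q+R\beta\cdot u)$, so that $\hat\sigma_n(\theta)=\E_xF(x)$. By \eqref{eq:stationary} and Lemmas \ref{lm:walk} and \ref{lm:dominate},
\[
|\E_x(F-\Pi F)(x)|\le\E_x|L_M(F-\Pi F)(x)|\lesssim y^{-10}\log n\le\delta.
\]
It remains to estimate $\E_x\Pi F(x)$.

We first show that a vector $w$ which is primitive modulo $m$ has a $U$-orbit of size $\gtrsim_\varepsilon m^{2-\varepsilon}$ modulo $m$. It suffices to prove the lower bound $\gtrsim l^{2j}$ modulo a prime power $l^j$. For odd $l$, the traceless matrix $w$ is not scalar modulo $l$. Its stabilizer in $\SL_2(\Z/l^j)$ therefore consists of the matrices $s+tw$ with $s^2+t^2\det w=1$, and there are at most $2l^j$ of these by Hensel's lemma. For $l=2$, use the open subgroup of quaternions $\sqrt{1-b\cdot b}+b$ with $b\in4\Z_2^3$, whose Haar measure is $db$. Such an element fixes $w$ modulo $2^j$ only if $2b\wedge w\equiv0$, a condition of measure $O(4^{-j})$. This proves the claim.

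Now let $d=\gcd(x_1,x_2,x_3,q)$ and $m=q/d$, and let $\nu$ be the uniform measure on the orbit of $x/d$ modulo $m$. Then
\[
\Pi F(x)=\frac{\sin2\pi R|\beta|}{2\pi R|\beta|}\,\hat\nu(a).
\]
The function $\hat\nu$ is constant on the orbit of $a$ modulo $m$. Parseval's identity and the claim give $|\hat\nu(a)|^2\lesssim_\varepsilon m^3/m^{4-2\varepsilon}$. By Lemma \ref{lm:sphere}(ii),
\[
\E_x|\hat\nu(a)|\lesssim_\varepsilon\sum_{d\mid q}d^{-1}(d/q)^{1/2-\varepsilon}\lesssim q^{-1/3}.\qedhere
\]
\end{proof}

\section{An Inverse Theorem}\label{sec:inverse}

This section proves that there are no other large values.

\begin{prop}\label{prop:minor}
If $|\hat\sigma_n(\theta)|\ge\delta$, then $\theta=a/q+\beta$, where $a\in\Z^3$ and both $q$ and $R|\beta|$ are at most $R^{1/400}$.
\end{prop}

Assume throughout that $\theta\in[0,1)^3$ and $|\hat\sigma_n(\theta)|\ge\delta$. Fix $i\in\{1,2,3\}$, and let $z(x)=\lfloor\theta_ix\rfloor\in\Z^3$, the floor being taken in each coordinate.

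Put $\omega=\sqrt{-n}$. For each $x\in S_n$, choose a standard basis vector $e_j$ with $u(x)=x\wedge e_j\ne0$, and define
\[
v(x)=x\wedge u(x)+\omega u(x)\in\Z[\omega]^3,\qquad \pi(x)=\big(v(x):v(x)\cdot z(x)\big)\in\PP^3(\C).
\]
Then $v(x)$ is isotropic and spans the $\omega$-eigenline of $v\mapsto x\wedge v$, and its real and imaginary parts span $x^\perp$. The point $\pi(x)$ lies on the quadric cone
\[
\mathcal V=\{(v:c)\in\PP^3(\C):v\cdot v=0\}.
\]
We think of $(v:c)$ as the plane $\{w:v\cdot w=c\}$. A \emph{generator} of $\mathcal V$ is a line obtained by fixing $v$ and varying $c$. Distinct $x,x'\in S_n$ give points on distinct generators, since otherwise the real vector $x-x'$ would be proportional to an isotropic vector.

Let $\mathfrak P$ be the set of ideals $\fp=(p,\omega-s)$ of $\Z[\omega]$, where $p\in\mathcal P$ and $s^2\equiv-n\pmod p$. Let $\ell_\fp(x)\subset\F_p^3$ be the $s$-eigenline of $v\mapsto x\wedge v$. We have $\ell_\fp(gx)=g\ell_\fp(x)$ for $g$ in the support of $\rho_x$. If $p\nmid|u(x)|^2$, then $v(x)\cdot u(x)=\omega|u(x)|^2\notin\fp$. In that case $v(x)\bmod\fp$ spans $\ell_\fp(x)$, and $\pi(x)\bmod\fp$ is a well-defined point of $\PP^3(\F_p)$.

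\subsection{Few Residue Classes}

\begin{lemma}\label{lm:classes}
There are a set $E_0\subseteq S_n$ with $|E_0|\ge R^{-14\eta}r_3(n)$, and sets $\Sigma_\fp\subseteq\PP^3(\F_p)$ with $|\Sigma_\fp|\lesssim y\delta^{-4}$, such that a proportion at least $\delta/8$ of the pairs $(x,\fp)\in E_0\times\mathfrak P$ satisfy
\begin{equation}\label{eq:good}
p\nmid|u(x)|^2\qquad\text{and}\qquad\pi(x)\bmod\fp\in\Sigma_\fp.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:stationary},
\begin{equation}\label{eq:expand}
\hat\sigma_n(\theta)=\E_x\E_{\fp\in\mathfrak P}\E_{g,h}\,e\big(\tr(hg\,x\theta^T)\big),
\end{equation}
where $g\sim\rho_x$, and $h$ is uniform among the elements of $G_p$ with $\ell(h)=g\ell_\fp(x)$.

Write $x\theta^T=Z(x)+t(x)$, where $Z(x)$ is an integer matrix and $t(x)$ has entries in $[0,1)$. The $i$th column of $Z(x)$ is $z(x)$. Partition $S_n$ into cells on which $x$ and $Z(x)$ are constant modulo $M$, and each entry of $t(x)$ varies by at most $\delta/1000$. This takes $O(M^{12}\delta^{-9})$ cells, hence at most $R^{13\eta}$. In each cell $E$ fix a point $x_0$, and put $W(x)=Z(x)-Z(x_0)$ for $x\in E$. Replacing $x\theta^T$ by $x_0\theta^T+W(x)$ changes \eqref{eq:expand} by at most $\delta/10$.

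Fix $E$ and $\fp$, and choose a nonzero vector $v_\ell$ on each isotropic line $\ell\subset\F_p^3$. If $\ell(h)=g\ell$, then
\begin{equation}\label{eq:kappa}
ph\equiv\kappa\,(gv_\ell)^T\pmod p
\end{equation}
for a unique nonzero isotropic vector $\kappa=\kappa(g,h)$. Thus $phg\equiv\kappa v_\ell^T$. The matrix $gW(x)$ is integral because $M$ divides $W(x)$, so
\[
\tr(hgW(x))\equiv\frac{\kappa\cdot W(x)^Tv_\ell}{p}\pmod1.
\]
Since $\rho_x=\rho_{x_0}$, for $x\in E$ with $\ell_\fp(x)=\ell$ the modified inner average in \eqref{eq:expand} equals $\Phi_\ell(W(x)^Tv_\ell)$, where
\[
\Phi_\ell(c)=\E_{g,h}\,e\big(\tr(hg\,x_0\theta^T)\big)\,e(\kappa\cdot c/p),\qquad c\in\F_p^3.
\]
The point is that the function $\Phi_\ell$ depends only on $E$, $\fp$ and $\ell$.

Suppose that the points of $E$ are typical. Given $\kappa$, there are $24$ matrices $h$ for which $ph\bmod p$ has column space $\F_p\kappa$, and each of them determines $gv_\ell$ through \eqref{eq:kappa}. So every value of $\kappa$ has probability $O(p^{-2})$. Thus $\Phi_\ell$ is the Fourier transform of a function $\varphi=O(p^{-2})$ supported on the $p^2-1$ nonzero isotropic vectors. We now use the fourth moment bound for the cone, as in \cite{MT04}. If $w\ne0$ is a sum $\kappa+\kappa'$ of isotropic vectors, then $\kappa$ lies on the plane $2\kappa\cdot w=w\cdot w$, which meets the cone in at most $2p$ points. Hence
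\[
\sum_c|\Phi_\ell(c)|^4=p^3\sum_w|\varphi*\varphi(w)|^2\lesssim p^3\big(p^3\cdot p^{-6}+p^{-4}\big)\lesssim1.
\]
It follows that $|\Phi_\ell(c)|\ge\delta/2$ for only $O(\delta^{-4})$ values of $c$. So the set
\[
\Sigma_{E,\fp}=\big\{(v_\ell:v_\ell\cdot z(x_0)+c_i):\ \ell\text{ isotropic},\ |\Phi_\ell(c)|\ge\delta/2\big\}
\]
has $O(y\delta^{-4})$ elements.

Call $(x,\fp)$ \emph{good} if $x$ is typical, $p\nmid|u(x)|^2$, and $|\Phi_\ell(W(x)^Tv_\ell)|\ge\delta/2$ for $\ell=\ell_\fp(x)$. A good pair with $x\in E$ satisfies $\pi(x)\bmod\fp\in\Sigma_{E,\fp}$. The first condition fails for a proportion at most $\delta/10$ of all pairs, by Lemma \ref{lm:typical}. The second fails for a proportion at most $(\log n)/|\mathcal P|\le\delta/20$. Since $|\Phi_\ell|\le1$, \eqref{eq:expand} shows that the proportion of good pairs is at least
\[
\delta-\frac\delta{10}-\frac\delta{10}-\frac\delta{20}-\frac\delta2=\frac\delta4.
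\]
The cells with fewer than $R^{-14\eta}r_3(n)$ points cover a proportion at most $R^{-\eta}\le\delta/8$ of $S_n$. So in some other cell $E_0$ the proportion of good pairs is at least $\delta/8$, and we take $\Sigma_\fp=\Sigma_{E_0,\fp}$.
\end{proof}

\subsection{An Algebraic Curve}
The next proof adapts the argument of Walsh \cite{Wal14}, in which a polynomial vanishing on a small sample is shown to vanish on a large set.

\begin{lemma}\label{lm:curve}
There are an irreducible curve $\mathcal C\subset\mathcal V$ of degree at most $y$, and a set $E\subseteq S_n$ with $|E|\ge R^{-15\eta}r_3(n)$, such that every $x\in E$ has content at most $R^{16\eta}$ and satisfies $\pi(x)\in\mathcal C$.
\end{lemma}

\begin{proof}
Choose $x_1,\dots,x_m$ independently and uniformly from $E_0$. Say that $(x,\fp)$ is \emph{covered} if, for some $j$, both $(x,\fp)$ and $(x_j,\fp)$ satisfy \eqref{eq:good} and $\pi(x)\equiv\pi(x_j)\pmod\fp$. Fix $\fp$, and for $b\in\Sigma_\fp$ let $\mu_b$ be the proportion of $x\in E_0$ that satisfy \eqref{eq:good} with $\pi(x)\equiv b$. The expected proportion of $x$ that satisfy \eqref{eq:good} but are not covered is
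\[
\sum_{b\in\Sigma_\fp}\mu_b(1-\mu_b)^m\le\frac{|\Sigma_\fp|}m.
\]
This is at most $\delta/16$ for a suitable $m\lesssim y\delta^{-5}=y^{3/2}$. Fix a sample for which a proportion at least $\delta/16$ of $E_0\times\mathfrak P$ is covered. Let $E_1$ consist of the $x\in E_0$ that are covered for at least $\delta|\mathfrak P|/32$ ideals $\fp$. Then $|E_1|\ge\delta|E_0|/32$.

Choose $D\lesssim y^{3/4}$ with $\binom{D+2}2\ge4m$. For a homogeneous polynomial $P$ of degree $D$ in three variables with integer coefficients, put
\[
P[x]=P\big(v_1(x),v_2(x),v(x)\cdot z(x)\big)\in\Z[\omega].
\]
The three arguments have absolute value at most $R^4$. So the conditions $P[x_j]=0$ form $2m$ linear equations, with integer coefficients at most $R^{4D}$ in absolute value, in at least $4m$ unknowns. By Siegel's lemma, they have a nonzero solution $P$ with coefficients at most $\binom{D+2}2R^{4D}$ in absolute value. Hence $|P[x]|\le R^{10D}$ for all $x\in S_n$.

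If $(x,\fp)$ is covered, then $P[x]\in\fp$ by homogeneity. So for $x\in E_1$, the integer $|P[x]|^2$ is divisible by at least $\delta|\mathcal P|/32$ primes larger than $y$. If it were nonzero, we would have
\[
y^{9/10}=\delta y\lesssim D\log R\lesssim y^{3/4}\log n,
\]
which is false. Thus $\pi(E_1)\subseteq\mathcal V\cap\{P(v_1,v_2,c)=0\}$.

As $P$ does not involve $v_3$, it does not vanish identically on the irreducible surface $\mathcal V$. The intersection is therefore a curve of degree at most $2D\le y$. One of its irreducible components $\mathcal C$ contains $\pi(x)$ for at least $|E_1|/y\ge2R^{-15\eta}r_3(n)$ points $x$. By Lemma \ref{lm:sphere}(ii) and the divisor bound, at most $R^{-16\eta+o(1)}r_3(n)$ of them have content larger than $R^{16\eta}$, and we discard these.
\end{proof}

The curve $\mathcal C$ contains points of different generators. Being irreducible, it meets every generator in a finite set.

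\subsection{Rigidity}
A rigid motion $\gamma(w)=hw+b$, with $h\in\SO_3(\R)$ and $b\in\R^3$, acts on planes, and hence on $\mathcal V$, by the projective transformation
\[
\gamma(v:c)=(hv:c+b\cdot hv).
\]
Let $\mathcal G$ be the group of rigid motions that preserve $\mathcal C$, and put $Y=R^{100\eta}$. Call $\gamma=(h,b)$ \emph{small} if $|b|\le4$ and the entries of $h$ and $b$ are rational with a common denominator at most $4Y^2$.

\begin{lemma}\label{lm:symmetries}
The linear parts of the small motions in $\mathcal G$ number more than $60$, and they preserve no common line.
\end{lemma}

\begin{proof}
For $\xi\in S_n$, let $\mathcal N(\xi)$ be the union of the sets $G_p(\xi)$ over the split primes $p\in(Y,2Y]$. Its size $\nu\gtrsim Y/\log Y$ does not depend on $\xi$. By \eqref{eq:stationary} and Cauchy--Schwarz, there are at least $R^{-30\eta}\nu^2r_3(n)$ triples $(\xi,g,g')$ with $g,g'\in\mathcal N(\xi)$ and $g\xi,g'\xi\in E$. Such a triple is determined by $x=g\xi$, $h=g'g^{-1}$ and $g^{-1}\in\mathcal N(x)$. We therefore obtain at least $R^{69\eta}r_3(n)$ distinct pairs $(x,h)$ with $x,hx\in E$. Here $h$ has denominator at most $4Y^2$ and takes $O(Y^4)$ values.

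To each pair attach the motion $\gamma=(h,b)$ with
\[
b=z(hx)-hz(x)=h\big(\theta_ix-z(x)\big)-\big(\theta_ihx-z(hx)\big).
\]
The two expressions for $b$ show that $\gamma$ is small, and that $O(Y^{10})$ motions occur in all. Since $v(hx)$ is proportional to $hv(x)$, we have $\gamma\pi(x)=\pi(hx)$. Thus $\pi(x)\in\mathcal C\cap\gamma^{-1}\mathcal C$.

If $\gamma\notin\mathcal G$, this intersection has at most $y^2$ points by B\'ezout's theorem. As $\pi$ is injective, these motions account for $O(Y^{10}y^2)$ pairs, which is fewer than $r_3(n)$. Hence there is one $x\in E$ that is paired with at least $R^{68\eta}$ rotations $h$ whose attached motions lie in $\mathcal G$.

The corresponding points $hx\in S_n$ are distinct. Indeed, if $h\ne h'$, then $h^{-1}h'-I$ has rank two and denominator $O(Y^4)$, so its kernel is spanned by an integer vector of length $O(Y^8)$. But every nonzero integer vector parallel to $x$ has length at least $R^{1-16\eta}$.

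If all these rotations preserved a line $\R a$, then the points $hx$ would lie on the two planes $a\cdot w=\pm a\cdot x$. This contradicts Lemma \ref{lm:sphere}(iii).
\end{proof}

\begin{lemma}\label{lm:center}
The group $\mathcal G$ consists of all rotations about some point $o\in\R^3$. Moreover $|o|\lesssim Y^6$, and $q_0o\in\Z^3$ for some positive integer $q_0\lesssim Y^6$.
\end{lemma}

\begin{proof}
Suppose that $\mathcal G$ contains the translation by some $b\ne0$. Choose $x\in E$ not parallel to $b$, so that $b\cdot v(x)\ne0$. The translates of $\pi(x)$ by multiples of $b$ are then infinitely many points of $\mathcal C$ on one generator, which is impossible. Thus taking linear parts embeds $\mathcal G$ in $\SO_3(\R)$.

The group $\mathcal G$ is real algebraic, so it is a Lie group with finitely many components. Its Lie algebra embeds in $\mathfrak{so}_3$, and so has dimension $0$, $1$ or $3$. In dimension $0$, the linear parts form a finite group of order more than $60$, which is cyclic or dihedral. In dimension $1$, they normalize a circle subgroup. In both cases they preserve a line, contrary to Lemma \ref{lm:symmetries}. So the Lie algebra is $\mathfrak{so}_3$, and $\mathcal G$ is compact. It fixes the barycenter $o$ of an orbit, and hence is the full rotation group about $o$.

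By Lemma \ref{lm:symmetries}, $\mathcal G$ contains small motions $(h,b)$ and $(h',b')$ such that $h$ and $h'$ are nontrivial with different axes. Then $o$ is the unique solution of
\[
(I-h)o=b,\qquad(I-h')o=b'.
\]
After clearing denominators, these equations have integer coefficients of size $O(Y^2)$. The bounds follow from Cramer's rule.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:minor}]
Take any $x\in E$, and write $v=v(x)$ and $z=z(x)$. The rotation through an angle $\phi$ about the line $o+\R x$ lies in $\mathcal G$. Its linear part multiplies $v$ by $e(\pm\phi/2\pi)$, so it sends $\pi(x)$ to
\[
\big(v:\ v\cdot o+e(\mp\phi/2\pi)\,v\cdot(z-o)\big).
\]
All these points lie on $\mathcal C$ and on one generator. Therefore $v\cdot(z-o)=0$. As $z-o$ is real, this means that $z-o=\lambda x$ for some $\lambda\in\R$.

Let $f\le R^{16\eta}$ be the content of $x$. Since $q_0\lambda x\in\Z^3$, we have $q_0f\lambda\in\Z$, so $\lambda$ is rational with denominator at most $R^{617\eta}$. Also
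\[
R|\theta_i-\lambda|=|\theta_ix-z+o|\lesssim R^{600\eta}.
\]
Apply this for $i=1,2,3$ and take a common denominator. Since $1851\eta<1/400$, the proposition follows.
\end{proof}

\section{Proof of the Main Results}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
We may assume that $n$ is large. By \eqref{eq:param}, we have $\delta\le\exp(-c\log n/\log\log n)$, so we may also assume that $|\hat\sigma_n(\theta)|\ge\delta$. Write $\theta=a/q+\beta$ as in Proposition \ref{prop:minor}, with $a/q$ in lowest terms. Then $H_n(\theta)\le q(1+R|\beta|)$, and Proposition \ref{prop:major} gives \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:all}]
Let $\chi=\big(\frac{-4n}{\cdot}\big)$, a nonprincipal character. The zero-free half-plane of \cite{OAI26} and the explicit formula \cite[Chapter 5]{IK04} give
\[
\sum_{y<p\le2y}\chi(p)\log p=O\big(y^{7/8}(\log n)^2\big)\qquad(2\le y\le n).
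\]
This is $o(y)$ for $y\ge(\log n)^{20}$. Since $n$ has $O(\log n)$ prime factors, regularity follows from the prime number theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bohr}]
For some $\tau\geq1$, the distance from $q\alpha$ to $\Z$ is $\gtrsim_\alpha q^{-\tau}$ for all $q\in\mathbb N$. Hence there is $\varepsilon=\varepsilon(\alpha)>0$ such that $H_n(\alpha m)\gtrsim_\alpha n^\varepsilon$ for all $m\in\Z^3$ with $0<|m|\le n^\varepsilon$. Now apply Theorem \ref{thm:decay} and the Erd\H os--Tur\'an--Koksma inequality, and decrease $c$ to absorb the factor $(\log n)^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:increment}]
Let $f=\one_B-\alpha\one_{Q_N}$, and let $\sigma_n$ be the uniform measure on $S_n$. We have $\langle\one_B,\sigma_n*\one_B\rangle=0$, and $\sigma_n*\one_{Q_N}=1$ at all but $O(RN^2)$ points of $Q_N$. Hence
\[
\int_{[0,1)^3}|\hat f|^2\,\hat\sigma_n\le-\alpha|B|+O(\alpha RN^2)\le-\frac{\alpha|B|}2.
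\]
Put $H=C\alpha^{-3}$. By Theorem \ref{thm:decay}, $|\hat\sigma_n(\theta)|\le\alpha/4$ whenever $H_n(\theta)>H$. Since $\|f\|_2^2\le|B|$, there is $q\le H$ with
\[
\int_{\|q\theta\|\le H/R}|\hat f|^2\ge\frac{\alpha|B|}{4H}\gtrsim\alpha^5|Q_N|.
\]

Let $L=\lfloor R/(100H)\rfloor$, and let $\psi(x)$ be the average of $f$ over $x+q\{1,\dots,L\}^3$. The multiplier of this average has modulus at least $1/2$ when $\|q\theta\|\le H/R$, so $\sum\psi^2\gtrsim\alpha^5|Q_N|$. As $|\psi|\le1$ and $\sum\psi=0$, it follows that $\sum\max(\psi,0)\gtrsim\alpha^5|Q_N|$. Only $O(RN^2)$ grids meet $Q_N$ without being contained in it, and they are negligible when $c$ is small. Thus $\psi(x)\gtrsim\alpha^5$ for some grid inside $Q_N$.
\end{proof}

For Theorem \ref{thm:random} we need a deterministic statement. Its proof follows the pigeonholing over scales in \cite{Bou86,Mag08}.

\begin{lemma}\label{lm:dense}
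For every $0<\rho<1$ there are positive integers $J,q_1,\dots,q_J$ and constants $\Gamma,n_0,c>0$ with the following property. Let $n_1,\dots,n_J\in[n_0,cN^2]$ be regular, and suppose that any two of them differ by a factor greater than $\Gamma$. Then for every $B\subseteq Q_N$ with $|B|\ge\rho|Q_N|$, there are $x\in B$ and $j\le J$ such that
\[
|B\cap(x+q_jS_{n_j})|\ge r_3(n_j)/J.
\]
\end{lemma}

\begin{proof}
On the ball $|\theta|\le1/(100N)$ we have $|\hat{\one_B}|\ge|B|/2$. So the integral of $|\hat{\one_B}|^2$ over this ball is at least $10\varepsilon|B|$, for some $\varepsilon=\varepsilon(\rho)>0$. By Theorem \ref{thm:decay}, there is an integer $H$ such that $|\hat\sigma_n(\theta)|\le\varepsilon$ whenever $n$ is large and regular and $H_n(\theta)>H$. Set
\[
J=\lceil1/\varepsilon\rceil,\qquad q_j=(H!)^j,\qquad\Gamma=(4Hq_J)^2,\qquad c=q_J^{-2}.
\]
Then $\hat\sigma_{n_j}(q_j\theta)\ge1/2$ on the ball.

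We claim that each $\theta$ satisfies $\hat\sigma_{n_j}(q_j\theta)<-\varepsilon$ for at most two $j$. For such $j$ we can write $\theta=\theta_0+\beta$ with $q_{j+1}\theta_0\in\Z^3$ and $|\beta|\le H/\sqrt{n_j}$. If $n_0$ is large, then $\theta_0$ is the point of $q_{J+1}^{-1}\Z^3$ nearest to $\theta$, so it does not depend on $j$. At most one such $j$ has $q_j\theta_0\notin\Z^3$. For the others $\hat\sigma_{n_j}(q_j\beta)<0$, which forces $1/(4q_J)\le\sqrt{n_j}\,|\beta|\le H$. By the choice of $\Gamma$, this too holds for at most one $j$.

The claim and Plancherel's theorem give
\[
\sum_{x\in B}\sum_{j\le J}\frac{|B\cap(x+q_jS_{n_j})|}{r_3(n_j)}=\sum_{j\le J}\int|\hat{\one_B}(\theta)|^2\,\hat\sigma_{n_j}(q_j\theta)\,d\theta\ge(5J\varepsilon-J\varepsilon-2)|B|\ge|B|,
\]
and the lemma follows by pigeonholing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:random}]
Apply Lemma \ref{lm:dense} with $\rho=\alpha/8$, and take $C$ so large that $C\geq q_J$ and that $r_3(n)\ge C$ implies $n\ge n_0$. Write $\mu=p_N|Q_N|$. We may assume that the stated range of $n$ is nonempty, and then $\mu\ge N$ by Lemma \ref{lm:sphere}(i).

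Fix $n_1,\dots,n_J$ in the range, separated as in Lemma \ref{lm:dense}. Join two points of $Q_N$ if their difference lies in some $q_jS_{n_j}$. Every set of at least $\rho|Q_N|$ vertices then spans a subgraph of maximum degree at least $C/(Jp_N)$.

We use the algorithm of Kleitman and Winston \cite{KW82}. Given an independent set $B$, start with $V=Q_N$ and $T=\varnothing$. While $|V|\ge\rho|Q_N|$, remove from $V$ the first vertex $x$ of maximum degree in $V$, in a fixed ordering. If $x\in B$, add it to $T$ and remove its neighbours as well. The final set $V=V(T)$ is determined by $T$ and disjoint from it, and
\[
T\subseteq B\subseteq T\cup V(T),\qquad|V(T)|<\frac{\alpha|Q_N|}8,\qquad|T|\le\tau\mu,\quad\text{where }\tau=\frac JC.
\]
If $B\subseteq\Omega_N$, $|B|\ge\alpha\mu/2$ and $\tau\le\alpha/4$, then $T\subseteq\Omega_N$ and $|\Omega_N\cap V(T)|\ge\alpha\mu/4$. By Chernoff's inequality, the probability that such an independent set exists is at most
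\[
\sum_{t\le\tau\mu}\frac{\mu^t}{t!}\,e^{-\alpha\mu/24}\le(e/\tau)^{\tau\mu}e^{-\alpha\mu/24}\le e^{-\alpha\mu/48},
\]
provided that $C$ is large. There are at most $N^{2J}$ tuples $(n_j)$. So with probability at least $1-e^{-c\mu}$, no tuple admits such an independent set, and also $|\Omega_N|\ge\mu/2$.

On this event, let $B\subseteq\Omega_N$ satisfy $|B|\ge\alpha|\Omega_N|$, and suppose that the conclusion fails for each of $q_1,\dots,q_J$. We can then choose $n_1,\dots,n_J$ in the range, one after another, so that $q_j^2n_j\notin D^2(B)$ and $n_j\notin[n_l/\Gamma,\Gamma n_l]$ for $l<j$. The set $B$ is independent in the graph attached to this tuple, which is a contradiction.
\end{proof}

\begin{thebibliography}{MSW02}
\bibitem[BBR26]{BBR26} V. Blomer, F. Brumley and M. Radziwi\l\l, \emph{Joint Linnik problems}, arXiv:2603.05609.
\bibitem[Bou86]{Bou86} J. Bourgain, \emph{A Szemer\'edi type theorem for sets of positive density in $\R^k$}, Israel J. Math. 54 (1986).
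\bibitem[BR12]{BR12} J. Bourgain and Z. Rudnick, \emph{Restriction of toral eigenfunctions to hypersurfaces and nodal sets}, Geom. Funct. Anal. 22 (2012).
\bibitem[Dav26]{Dav26} J. Davies, \emph{Measurable obstructions for unmeasurable colourings}, arXiv:2610.12301.
\bibitem[Duk88]{Duk88} W. Duke, \emph{Hyperbolic distribution problems and half-integral weight Maass forms}, Invent. Math. 92 (1988).
\bibitem[DSP90]{DSP90} W. Duke and R. Schulze-Pillot, \emph{Representation of integers by positive ternary quadratic forms and equidistribution of lattice points on ellipsoids}, Invent. Math. 99 (1990).
\bibitem[EMV13]{EMV13} J. Ellenberg, P. Michel and A. Venkatesh, \emph{Linnik's ergodic method and the distribution of integer points on spheres}, in Automorphic Representations and $L$-Functions, Tata Institute, 2013.
\bibitem[FKW90]{FKW90} H. Furstenberg, Y. Katznelson and B. Weiss, \emph{Ergodic theory and configurations in sets of positive density}, in Mathematics of Ramsey Theory, Springer, 1990.
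\bibitem[Gal71]{Gal71} P. X. Gallagher, \emph{A larger sieve}, Acta Arith. 18 (1971).
\bibitem[GP26]{GP26} C. Giannitsi and E. A. Palsson, \emph{Sharp thresholds for distance patterns in random subsets of $\Z^d$}, arXiv:2609.36022.
\bibitem[HV09]{HV09} H. A. Helfgott and A. Venkatesh, \emph{How small must ill-distributed sets be?}, in Analytic Number Theory: Essays in Honour of Klaus Roth, Cambridge Univ. Press, 2009.
\bibitem[IK04]{IK04} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.
\bibitem[Kha19]{Kha19} I. Khayutin, \emph{Joint equidistribution of CM points}, Ann. of Math. 189 (2019).
\bibitem[KW82]{KW82} D. J. Kleitman and K. J. Winston, \emph{On the number of graphs without $4$-cycles}, Discrete Math. 41 (1982).
\bibitem[Lin68]{Lin68} Yu. V. Linnik, \emph{Ergodic Properties of Algebraic Fields}, Springer, 1968.
\bibitem[Lub94]{Lub94} A. Lubotzky, \emph{Discrete Groups, Expanding Graphs and Invariant Measures}, Birkh\"auser, 1994.
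\bibitem[LPS87]{LPS87} A. Lubotzky, R. Phillips and P. Sarnak, \emph{Hecke operators and distributing points on $S^2$. II}, Comm. Pure Appl. Math. 40 (1987).
\bibitem[LM20]{LM20} N. Lyall and \'A. Magyar, \emph{Distances and trees in dense subsets of $\Z^d$}, Israel J. Math. 240 (2020).
\bibitem[Mag07]{Mag07} \'A. Magyar, \emph{On the distribution of lattice points on spheres and level surfaces of polynomials}, J. Number Theory 122 (2007).
\bibitem[Mag08]{Mag08} \'A. Magyar, \emph{On distance sets of large sets of integer points}, Israel J. Math. 164 (2008).
\bibitem[MSW02]{MSW02} \'A. Magyar, E. M. Stein and S. Wainger, \emph{Discrete analogues in harmonic analysis: spherical averages}, Ann. of Math. 155 (2002).
\bibitem[MT04]{MT04} G. Mockenhaupt and T. Tao, \emph{Restriction and Kakeya phenomena for finite fields}, Duke Math. J. 121 (2004).
\bibitem[OAI26]{OAI26} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\operatorname{Re}s>7/8$}, preprint, 30 September 2026, github.com/openai/math.
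\bibitem[Wal14]{Wal14} M. N. Walsh, \emph{The algebraicity of ill-distributed sets}, Geom. Funct. Anal. 24 (2014).
\end{thebibliography}
\end{document}
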